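\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Or}{{\rm O}}
\newcommand{\Ost}{\widetilde{{\rm O}}^{+}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[]{Birational type of the modular varieties of unimodular lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The orthogonal group of a unimodular lattice of signature $(2,n)$ defines an arithmetic quotient of type IV.
We prove that this variety is rationally connected for $n\leq22$ and of general type for $n\geq23$.
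We also prove that three moduli spaces of polarized O'Grady tenfolds are rationally connected.
\end{abstract}

\maketitle

\section{Introduction}

The modular varieties of unimodular lattices are the orthogonal counterpart of the Siegel modular varieties $\mathcal{A}_g$.
In small dimension they parametrize Coble surfaces, Enriques surfaces, quartic surfaces and EPW sextics.
In this article we determine their Kodaira dimension in every dimension.

Let $L$ be a unimodular lattice of signature $(2,n)$ with $n\geq3$.
Thus $L$ is the odd lattice $I_{2,n}$ or, if $n\equiv2$ mod $8$, possibly the even lattice $II_{2,n}$.
We write $\D_L$ for the associated Hermitian symmetric domain and $\Or^+(L)$ for the group of isometries preserving it.
The quotient
\begin{equation*}
\F_L=\Or^+(L)\backslash\D_L
\end{equation*}
is a quasi-projective variety of dimension $n$.

\begin{theorem}\label{main}
The variety $\F_L$ is rationally connected if $n\leq22$, and of general type if $n\geq23$.
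\end{theorem}

The two ends of the series were known.
In his work on 2-elementary $K3$ surfaces, Ma \cite{Ma1} showed that $\F_L$ is rational for $II_{2,10}$ and $II_{2,18}$.
The Appendix of that paper explains that $\F_{I_{2,n}}$ is rational for $n\leq16$ and unirational for $n=17,18$.
Quartic surfaces and EPW sextics give unirationality for $n=19,20$ (see \cite{Ma2}, \cite{L-O}).
At the other end, general type was proved for $I_{2,n}$ with $n\geq39$ by Ma \cite{Ma2},
for $II_{2,n}$ with $n\geq42$ by Gritsenko--Hulek--Sankaran \cite{GHS3},
and recently for $II_{2,26}$ by M\"uller--Scheithauer \cite{M-S}.
Theorem \ref{main} closes the gap $21\leq n\leq38$, and shows that no intermediate Kodaira dimension occurs.
We quote the results for $n\leq20$ and give a proof for all $n\geq21$.

The cases $n=21,22$ follow from a result on root lattices.
For a root lattice $R$ embedded primitively in $E_8\subset II_{2,26}$, let $M_R$ be its orthogonal complement in $II_{2,26}$.
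Let $\X_R$ be the quotient of $\D_{M_R}$ by the stable orthogonal group.
Its dimension is $26-{\rm rk}\,R$.

\begin{theorem}\label{root}
The variety $\X_R$ is rationally connected for $R=D_4$, $D_5$, $A_5$ and $A_4\oplus A_1$.
It has Kodaira dimension $0$ for $R=A_4$ and $A_3\oplus A_2$.
\end{theorem}

\begin{corollary}\label{OG}
The $21$-dimensional moduli spaces of polarized hyperk\"ahler manifolds of OG10 type
with (degree, divisibility) equal to $(2,1)$, $(12,3)$ and $(30,3)$ are rationally connected.
\end{corollary}

The last two are among the three such moduli spaces that were conjectured to be uniruled in \cite{GHS4}.

Both halves of Theorem \ref{main} concern the existence of modular forms of small weight vanishing on the mirrors of reflections.
Our tool is to restrict such forms to special subvarieties, where the degrees of the mirrors are coefficients of Eisenstein series.

For $n\leq22$ we show in this way that the powers of a quasi-pullback of the Borcherds form $\Phi_{12}$ are the only forms of their slope.
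This is a Koecher principle for an arrangement, in the spirit of Looijenga \cite{Lo}, and it produces a birational model of Fano type.
Degrees of mirrors were used to prove uniruledness in \cite{G-H} and \cite{BBFW},
and Fano models were obtained from reflective forms in \cite{M-O}.

For $n\geq23$ we count the conditions imposed by the mirrors, as in \cite{GHS3} and \cite{Ma2}.
Three changes bring the count down to the sharp bound.
First, we do not divide off a cusp form, but show that the cusps impose a negligible number of conditions.
Second, we use the Khovanskii--Teissier inequality to account for the intersections of the mirrors.
Third, we continue a Borcherds relation of Laza--O'Grady \cite{L-O} beyond $n=25$.
It acquires poles, but only along a divisor of very small degree.
The case $n=29$ is the tightest and needs an auxiliary flag of special subvarieties.

Our method gives no parametrizations.
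We do not know whether the rationally connected varieties in Theorem \ref{root} are unirational,
and we do not settle the two rationality questions left open in \cite{Ma1}.

In \S\ref{sec:Heegner} we collect what we need on Heegner divisors.
Theorem \ref{root} and Corollary \ref{OG} are proved in \S\ref{sec:small}.
The cusps are studied in \S\ref{sec:cusp}, and the case $n\geq23$ is completed in \S\ref{sec:large}.

\section{Heegner divisors}\label{sec:Heegner}

Root lattices are negative definite.
We call $N(x)=-(x,x)$ the \textit{norm} of $x$, and a vector of norm $2$ a \textit{root}.
We write $\det M=|M^{\vee}/M|$ and $s_+=\max(s,0)$.
Factorials of half-integers are defined by the gamma function.

\subsection{Pluricanonical forms}

Let $M$ be a lattice of signature $(2,d)$ with $d\geq3$, and let $\LL$ be the bundle of modular forms of weight $1$ on $\D_M$.
For $M$ even, $\Ost(M)\subset\Or^+(M)$ is the subgroup acting trivially on $M^{\vee}/M$.

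\begin{theorem}[\cite{GHS1}, \cite{Ma2}]\label{canonical}
Let $d\geq9$ and let $\Gamma\subset\Or^+(M)$ be a finite-index subgroup containing $-1$.
Then $\Gamma\backslash\D_M$ has a projective toroidal compactification $X$ with canonical singularities.
For an integer $s\geq0$ and sufficiently divisible $m$, the sections of $m(K_X+s\LL)$ are the modular forms of weight $m(d+s)$
that vanish to order $\geq m$ along the mirror of every reflection in $\Gamma$ and along every boundary divisor.
\end{theorem}

For a unimodular lattice $L$, let $H_i$ be the sum of the hyperplanes $x^{\perp}\subset\D_L$ over the pairs $\pm x\in L$ of norm $i$.
The mirrors of $\Or^+(L)$ form the divisor $H_1+H_2$.
Of course $H_1=0$ if $L$ is even.

\subsection{Degree and volume}

By a \textit{Heegner divisor} on $\D_M$ we mean a real linear combination of rational hyperplanes $x^{\perp}$
that is invariant under some finite-index subgroup $\Gamma\subset\Or^+(M)$ and consists of finitely many orbits.
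Consider a class $E=t\LL-D$ with $D$ an effective Heegner divisor.
Choose $\Gamma$ neat, and take the closure of $D$ in a smooth projective toroidal compactification.
We put
\begin{equation*}
\deg E=\frac{E\cdot\LL^{d-1}}{\LL^d}, \qquad \vol E=\frac{\text{volume of } E}{\LL^d}.
\end{equation*}

The bundle $\LL$ is pulled back from an ample bundle on the Baily--Borel compactification, whose boundary has dimension $\leq1$.
So boundary divisors have degree $0$, and $\deg$ is defined for all divisor classes on $\Gamma\backslash\D_M$.
It is positive on nonzero effective divisors.
By the Koecher principle, the sections of $mE$ are the modular forms of weight $mt$ with divisor $\geq mD$.
Hence $\deg E$ and $\vol E$ do not depend on our choices.
Moreover, $\vol E\geq\vol E'$ if $E-E'$ is $\Q$-linearly equivalent to an effective divisor on $\Gamma\backslash\D_M$.

A hyperplane $Y=x^{\perp}$ is the domain of the lattice $x^{\perp}\cap M$, and its normal bundle is $\LL^{-1}$.
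We therefore restrict classes to $Y$ by the rule $Y|_Y=-\LL$.

\begin{proposition}\label{volume}
$(1)$ We have $\vol E\leq(\deg E)_+^d$.

$(2)$ Let $d\geq4$ and let $D'$ be an effective Heegner divisor.
Suppose that $\vol((E-uD')|_Y)\leq\varphi(u)$ for all $0\leq u\leq s$ and all hyperplanes $Y$ in $D'$. Then
\begin{equation*}
\vol E-\vol(E-sD')\leq d\cdot\deg D'\cdot\int_0^s\varphi(u)\,du.
\end{equation*}
\end{proposition}

\begin{proof}
The first assertion follows from Fujita approximation and the Khovanskii--Teissier inequality, because $\LL$ is nef and big.

By \cite{BFJ}, the volume is continuously differentiable on the big cone.
Its derivative in the direction of a prime divisor is $d$ times the restricted volume.
The restricted volume is at most the volume of the restricted class on the normalization of that divisor.
For the divisor defined by $Y$, the restricted sections are modular forms on $Y$.
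So, after dividing by $\LL^d$, the derivative at $E-uD'$ is at most $d\,\varphi(u)$ times the degree of that divisor.
Summing over the components of $D'$ and integrating gives $(2)$.
\end{proof}

\subsection{Calculation of degrees}\label{ssec:degree}

Let $M$ be even and $\mu\in M^{\vee}/M$, and let $m>0$ satisfy $m\equiv N(\mu)/2$ mod $\Z$.
Let $Z(m,\mu)$ be the sum of $x^{\perp}$ over all $x\in M+\mu$ of norm $2m$.
Put
\begin{equation*}
\gamma_d=\frac{(2\pi)^{d/2+1}}{(d/2)!}.
\end{equation*}
Up to sign, the degree of $Z(m,\mu)$ is a coefficient of the Eisenstein series of weight $d/2+1$ (\cite{B-K}, \cite{Ku}).
Writing out this coefficient (\cite{B-Ks}), we have
\begin{equation}\label{degree}
\deg Z(m,\mu)=\frac{\gamma_d\,m^{d/2}}{\sqrt{\det M}}\,\mathfrak{S},
\end{equation}
where
\begin{equation*}
\mathfrak{S}=\sum_{c\geq1}\ \sum_{a\in(\Z/c)^{\times}}c^{-d-2}\sum_{y\in M/cM}e^{2\pi ia(N(y+\mu)/2-m)/c}.
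\end{equation*}
The innermost Gauss sum has absolute value at most $c^{d/2+1}\sqrt{\det M}$. Hence
\begin{equation*}
|\mathfrak{S}-1|\leq\sqrt{\det M}\,\sum_{c\geq2}(c-1)c^{-d/2-1}.
\end{equation*}
This is less than $10^{-2}$ if $d\geq19$ and $\det M\leq20$.
It is less than $5\cdot10^{-4}$ if $d\geq26$ and $\det M\leq60$.
\textit{From now on, $A\approx B$ means $|A/B-1|<5\cdot10^{-4}$.}
The numbers $\gamma_d$ decrease for $d\geq19$, and have the following rounded values.
\begin{center}
\begin{tabular}{c|cccccc}
$d$ & 19 & 20 & 21 & 26 & 27 & 28\\
$\gamma_d$ & 212.1 & 166.0 & 126.9 & 24.0015 & 16.2234 & 10.7718\\ \hline
$d$ & 29 & 30 & 31 & 32 & 34 & \\
$\gamma_d$ & 7.0300 & 4.5121 & 2.8497 & 1.7719 & 0.6549 &
\end{tabular}
\end{center}

Let $L=I_{2,n}$.
Recall that $c\in L$ is \textit{characteristic} if $(c,x)\equiv N(x)$ mod $2$ for all $x\in L$.
In that case $N(c)\equiv n-2$ mod $8$.
The even part $L_0$ of $L$ has determinant $4$. So for $n\geq26$ we have
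\begin{equation}\label{H1H2}
\deg H_2\approx\gamma_n/4, \qquad \deg H_1\approx2^{-n/2}\gamma_n/4.
\end{equation}

\begin{lemma}\label{restricted degree}
Let $P\subset L=I_{2,n}$ be a primitive negative definite sublattice with $2\nu$ roots, and let $M=P^{\perp}$ have signature $(2,d)$.
Assume that $d\geq26$ and that the even part of $M$ has determinant $\leq60$.
If $P$ contains no characteristic vector of $L$, then
\begin{equation*}
\deg(H_2|_{\D_M})+\nu\approx\frac{\gamma_d}{4\sqrt{\det P}}\sum_{y\in P^{\vee}}\Bigl(1-\frac{N(y)}{2}\Bigr)_+^{d/2}.
\end{equation*}
If $P$ contains a characteristic vector $c$ of $L$, the same holds with $4$ replaced by $2$ and the sum restricted to those $y$ with $(y,c)$ even.
\end{lemma}

\begin{proof}
The projection $L\to P^{\vee}$ is surjective with kernel $M$.
We sort the roots of $L$ by their images $y$.
In the first case $M$ is odd.
The vectors of even norm over $y$ form one coset of the even part of $M$, whose determinant is $4\det P$.
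In the second case $M$ is even of determinant $\det P$, and the vectors over $y$ have norm $\equiv(y,c)$ mod $2$.
Now apply \eqref{degree}, and divide by $2$ to identify $x$ with $-x$.
Each of the $\nu$ hyperplanes containing $\D_M$ contributes $-1$.
\end{proof}

\subsection{Borcherds products}\label{ssec:Borcherds}

Let $R\subset II_{2,26}$ be a primitive negative definite sublattice of rank $\leq7$ containing a root, and put $M_R=R^{\perp}$.
The quasi-pullback $\Psi_R$ of $\Phi_{12}$ is a cusp form for $\Ost(M_R)$ with character $\det$ and weight
\begin{equation*}
k_R=12+\tfrac12\#\{\text{roots of } R\}
\end{equation*}
(\cite{Bo1}, \cite{GHS5} \S8).
Its divisor is $H_R+H_R'$.
Here $H_R$ is the reduced sum of the mirrors of the roots of $M_R$.
The divisor $H_R'$ is the sum of $\alpha^{\perp}\cap\D_{M_R}$ over the pairs of roots $\pm\alpha\in II_{2,26}$ that lie neither in $R$ nor in $M_R$.

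Let $21\leq n\leq24$ and $R=D_{26-n}$, where $D_3=A_3$ and $D_2=A_1^2$.
Then $M_R$ is the even part of $I_{2,n}$.
A norm $1$ vector of $I_{2,n}$ and a suitable norm $1$ vector of $R^{\vee}$ add up to a root of $II_{2,26}$. Thus
\begin{equation}\label{D-tower}
{\rm div}(\Psi_R)\geq H_1+H_2.
\end{equation}

The next lemma continues these forms to larger $n$.
For $n\leq25$ the relation is used in \cite{L-O}.

\begin{lemma}\label{product}
Let $L=I_{2,n}$ with $n=26+r$ and $-1\leq r\leq3$. Then
\begin{equation*}
(12+r(r+1))\LL\sim_{\Q}H_2-2rH_1+(\text{effective divisor}).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\vartheta_3=\sum_j q^{j^2/2}$, $\vartheta_4=\sum_j(-1)^jq^{j^2/2}$ and $\vartheta_2=\sum_j q^{(j+1/2)^2/2}$.
Write $L_0^{\vee}/L_0=\{0,v,s,s'\}$, where $v$ is the class of $L\backslash L_0$. Define
\begin{equation*}
f_0=\frac{\vartheta_3^{-r}+\vartheta_4^{-r}}{2\eta^{24}}, \qquad
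f_v=\frac{\vartheta_3^{-r}-\vartheta_4^{-r}}{2\eta^{24}}, \qquad
f_s=f_{s'}=\frac{\vartheta_2^{-r}}{2\eta^{24}}.
\end{equation*}
If we replace the exponent $-r$ by $8-r$, we get the vector-valued theta series of the positive definite lattice of type $D_{8-r}$, divided by $\eta^{24}$.
That lattice has the same discriminant form as $L_0$.
The forms $\vartheta_i^8$ have no zeros and are permuted by ${\rm SL}_2(\Z)$ in weight $4$.
Hence $(f_0,f_v,f_s,f_{s'})$ is a weakly holomorphic modular form of weight $1-n/2$ for the Weil representation of $L_0$.
We have
\begin{gather*}
f_0=q^{-1}+24+2r(r+1)+O(q), \qquad f_v=-2rq^{-1/2}+O(q^{1/2}),\\
f_s=2^{-r-1}q^{-1-r/8}\bigl(1+(24-r)q+O(q^2)\bigr).
\end{gather*}
In particular, the principal part of $f_s$ is nonnegative.
The Borcherds lift (\cite{Bo2} Theorem 13.3) of an integral multiple of this form gives the relation.
\end{proof}

\section{The case $n\leq22$}\label{sec:small}

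\subsection{A descent}

We keep the notation of \S\ref{ssec:Borcherds}.
Linear equivalence is understood on the quotient by a sufficiently small finite-index subgroup.

\begin{lemma}\label{descent}
Let ${\rm rk}\,R\leq6$ and $t\leq k_R$.
Suppose that $t\LL-H_R\sim_{\Q}E$ for an effective $\Q$-divisor $E\neq H_R'$.
Then there is a root $\alpha\in II_{2,26}$, lying neither in $R$ nor in $M_R$, with the following properties.
The saturation $S$ of $R+\Z\alpha$ is negative definite, and either

$(a)$ $t\LL-H_S$ is $\Q$-effective on $\D_{M_S}$, or

$(b)$ $(t+1)\LL-H_S$ is $\Q$-effective on $\D_{M_S}$, and $\det S\leq\frac12\det R$.
\end{lemma}

\begin{proof}
The divisor $E-H_R'$ is nonzero of degree $t-k_R\leq0$, so it is not effective.
Let $0\leq a<1$ be maximal such that $E-aH_R'$ is effective.
Then $E'=(E-aH_R')/(1-a)$ does not contain some component $Y=\D_{M_S}$ of $H_R'$, and
\begin{equation*}
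E'\sim_{\Q}t'\LL-H_R, \qquad t'=\frac{t-ak_R}{1-a}\leq t.
\end{equation*}
Restricting $E'$ to $Y$, we see that $t\LL-H_R|_Y$ is $\Q$-effective.

If $Y$ is not a component of $H_R$, then $H_R|_Y\geq H_S$ and $(a)$ holds.
Otherwise $H_R|_Y\geq H_S-\LL$, and $S$ contains a root $\delta\in M_R$.
The roots of $R\oplus\Z\delta$ are $\pm\delta$ and those of $R$, so this lattice does not contain $\alpha$.
It therefore has index $\geq2$ in $S$, which gives $(b)$.
\end{proof}

\begin{proposition}\label{rigid}
Let $R$ be one of the six lattices in Theorem \ref{root}.
Then every modular form of weight $mk_R$ on $\D_{M_R}$ with divisor $\geq mH_R$ is a constant multiple of $\Psi_R^m$.
\end{proposition}

\begin{proof}
Suppose not.
By the Koecher principle, Lemma \ref{descent} then applies with $t=k_R$.
For any resulting $S$, with $d=26-{\rm rk}\,S$, we use the estimate
\begin{equation}\label{HS}
\deg H_S\geq0.99\,\frac{\gamma_d}{2\sqrt{\det S}}.
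\end{equation}
It holds for $d\geq19$ and $\det S\leq20$ by \eqref{degree}.

If $R$ is irreducible, then $R+\Z\alpha$ is an irreducible root lattice of rank ${\rm rk}\,R+1$ containing $R$.
This gives the following table.
\begin{center}
\begin{tabular}{c|cccc}
$R$ & $D_4$ & $A_4$ & $D_5$ & $A_5$\\ \hline
$k_R$ & 24 & 22 & 32 & 27\\
$\det S\leq$ & 4 & 6 & 4 & 7\\
$\deg H_S>$ & 31 & 25 & 40 & 30
\end{tabular}
\end{center}
In each case $(k_R+1)\LL-H_S$ has negative degree, a contradiction.

Let $R=A_4\oplus A_1$ or $A_3\oplus A_2$, so that $t\leq23$ and $\det R\leq12$.
The root lattice $R+\Z\alpha$ has rank $6$ and at most two irreducible components, so its determinant is at most $16$.
If $\det S\leq8$, then $\deg H_S>28$ by \eqref{HS}, a contradiction.
Hence $\det S>8$.
It follows that $S=R+\Z\alpha$ and that $(a)$ holds.

Since $t<k_S$, we may apply Lemma \ref{descent} to $S$.
The resulting lattice $S'$ contains a root lattice of rank $7$ with at most two components, so $\det S'\leq20$.
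In case $(a)$ we have $\deg H_{S'}>23.4>t$.
In case $(b)$ we have $\det S'\leq8$, and so $\deg H_{S'}>36>t+1$.
Both are impossible.
\end{proof}

\subsection{Rational connectedness}

\begin{proof}[Proof of Theorem \ref{root}]
Let $\Gamma=\pm\Ost(M_R)$, and let $X$ be a compactification of $\X_R$ as in Theorem \ref{canonical}.
Put $s=k_R-\dim X$.
For $R=D_4$, $D_5$, $A_5$, $A_4\oplus A_1$ we have $s=2,11,6,2$ respectively.
For the other two lattices $s=0$.

We claim that $\Psi_R$ vanishes on the mirror of every reflection $\sigma\in\Gamma$.
If $\sigma\in\Ost(M_R)$, then $\Psi_R\circ\sigma=-\Psi_R$.
If $-\sigma\in\Ost(M_R)$, then $\Psi_R\circ\sigma=(-1)^{s+1}\Psi_R$.
This proves the claim for even $s$.
For $R=D_5$ we have $\Gamma=\Or^+(I_{2,21})$, and the claim is \eqref{D-tower}.

The lattice $M_R$ has no proper even overlattice.
So every primitive isotropic vector lies in a unimodular hyperbolic plane, and the translations of $\Gamma$ at each cusp belong to $\Ost(M_R)$.
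Thus the cusp form $\Psi_R$ vanishes to order $\geq1$ on each boundary divisor.
By Theorem \ref{canonical} and Proposition \ref{rigid}, we get $h^0(m(K_X+s\LL))=1$ for all sufficiently divisible $m$.
For $s=0$ this says that $X$ has Kodaira dimension $0$.

Let $s>0$.
Since $\LL$ is semiample and big, we can choose a big divisor $\Theta\sim_{\Q}s\LL$ with $(X,\Theta)$ klt.
By \cite{BCHM}, this pair has a log terminal model $(X',\Theta')$ on which $K_{X'}+\Theta'$ is semiample.
Its Iitaka dimension is $0$, so $K_{X'}+\Theta'\sim_{\Q}0$.
Write $\Theta'\sim_{\Q}A+B$ with $A$ ample and $B$ effective.
For small $\epsilon>0$, the pair $(X',(1-\epsilon)\Theta'+\epsilon B)$ is klt and log Fano.
Hence $X'$ is rationally connected by Zhang \cite{Zh}.
\end{proof}

The varieties $\X_{D_5}$ and $\X_{D_4}$ dominate $\F_{I_{2,21}}$ and $\F_{I_{2,22}}$ respectively.
This proves Theorem \ref{main} for $n=21,22$.

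\begin{proof}[Proof of Corollary \ref{OG}]
Let $h$ be the polarization class.
By the Torelli theorem and Onorati's calculation of the monodromy group \cite{On},
the moduli space is birational to the quotient of $\D_{h^{\perp}}$ by a group containing $\Ost(h^{\perp})$.
We have $h^{\perp}\simeq II_{2,18}\oplus Q$, where $Q$ is an even negative definite ternary lattice of determinant $6$, $4$, $10$ respectively (\cite{GHS4}).
There is only one such lattice for each of these determinants.
So $Q$ is the complement in $E_8$ of $R=A_5$, $D_5$, $A_4\oplus A_1$ respectively, and $h^{\perp}\simeq M_R$.
\end{proof}

\section{The cusp obstruction}\label{sec:cusp}

In this section $L$ is unimodular of signature $(2,n)$ with $n\geq25$.

\begin{proposition}\label{cusp}
Suppose that $\vol(n\LL-H_1-H_2)$ is larger than $6^n$ when $L$ is odd, or larger than $12^n$ when $L$ is even.
Then $\F_L$ is of general type.
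\end{proposition}

\subsection{Masses}

Put $g_{\rho}=\prod_{i=1}^{\rho}\pi^{-i/2}(i/2-1)!$.
For a lattice $P$ of rank $\rho$ with local densities $\alpha_p(P)$, put
\begin{equation*}
\mu(P)=2g_{\rho}(\det P)^{(\rho+1)/2}\prod_p\alpha_p(P)^{-1}.
\end{equation*}
For definite $P$, this is the mass of the genus of $P$, by Siegel's formula.
For $P=L$ it is the Hirzebruch--Mumford volume of $\Or(L)$, and $\LL^n=4\mu(L)$ on $\F_L$ (\cite{GHS2} \S\S1--2).

We need only crude bounds, which can be read off from the formulas for $\alpha_p$ in \cite{Ki} Theorem 5.6.3 (see also \cite{GHS2} \S3).
If $P$ has rank $\geq23$ and cyclic discriminant group, then $\prod_p\alpha_p(P)\geq1$.
Also, $\prod_p\alpha_p(L)$ is at most $4$ for odd $L$ and at most $2^{n+2}$ for even $L$.
Hence
\begin{equation}\label{mass}
\mu(P)\leq2g_{\rho}(\det P)^{(\rho+1)/2}, \qquad
\LL^n\geq\begin{cases}2g_{n+2} & (L \text{ odd}),\\ 2^{1-n}g_{n+2} & (L \text{ even}).\end{cases}
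\end{equation}

\subsection{Fourier coefficients}

The variety $\F_L$ has at most two $0$-dimensional cusps.
Let $e\in L$ be a primitive isotropic vector.
The lattice $M=e^{\perp}/\Z e$ is unimodular of signature $(1,n-1)$.
Let $C$ be its positive cone.
The translations in $\Or^+(L)$ at this cusp form the even part $M_0$ of $M$.
A modular form for $\Or^+(L)$ thus has Fourier coefficients $a(y)$ indexed by $y\in M_0^{\vee}\cap\overline{C}$, and these are $\Or^+(M)$-invariant.

Every boundary divisor corresponds, at some such cusp, to a primitive vector $x$ of $M_0$ in $\overline{C}$.
The vanishing order along it is $\min\{(y,x)\,|\,a(y)\neq0\}$.

\begin{lemma}\label{Minkowski}
Let $m>0$ and $y\in M_0^{\vee}\cap\overline{C}$.
Suppose that $(y,x)\geq m$ for all primitive $x\in M\cap\overline{C}$ with $(x,x)\leq2n$.
Then $(y,x)\geq m$ for all nonzero $x\in M\cap\overline{C}$.
\end{lemma}

\begin{proof}
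The hypothesis for isotropic $x$ shows that $y\in C$.
Among the nonzero $x\in M\cap\overline{C}$ that minimize $(y,x)$, choose one with $(x,x)$ minimal.
It is primitive.
Suppose that $(x,x)>2n$.

Let $\omega$ be the volume of the unit ball of dimension $n-1$.
An inscribed cube gives $\omega\geq(2/\sqrt{n})^{n-1}$.
The symmetric convex set $\{l\,|\,x\pm l\in C\}$ therefore has volume $\frac{2}{n}\omega\,(x,x)^{n/2}>2^n$.
By Minkowski's theorem it contains a nonzero $l\in M$.
The minimality of $(y,x)$ forces $(y,l)=0$, and so $(l,l)<0$.
Then one of $x\pm l$ has smaller square than $x$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cusp}]
Consider modular forms of weight $nm$.
We impose the conditions $a(y)=0$ for $(y,x)<m$, where $x$ runs over the $\Or^+(M)$-orbits of primitive vectors in $\overline{C}$ with $(x,x)\leq2n$.
By Lemma \ref{Minkowski}, this ensures vanishing to order $m$ on the boundary.
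We count these conditions modulo $o(m^n)$.

Let $(x,x)=k>0$, and let $G_x$ be the finite stabilizer of $x$ in $\Or^+(M)$.
The lattice $M_0^{\vee}$ has covolume $\geq1/2$, so $x$ imposes at most
\begin{equation*}
\frac{2\omega\,m^n}{n\,k^{n/2}|G_x|}
\end{equation*}
conditions.
The lattice $P=x^{\perp}$ has cyclic discriminant group of order $k$, with bilinear form determined by $k$.
It therefore lies in one of at most three genera (\cite{Ni}).
The pair $(M,x)$ is recovered from $P$ and one element of $P^{\vee}/P$, whose stabilizer in $\Or(P)$ is $G_x$.
By \eqref{mass}, the sum of $|G_x|^{-1}$ over the orbits with $(x,x)=k$ is at most $6k\,g_{n-1}k^{n/2}$.
Since $\omega g_{n-1}=2g_{n-2}/(n-1)$, the number of conditions for all $1\leq k\leq2n$ is at most
\begin{equation*}
24\,\frac{2n+1}{n-1}\,g_{n-2}m^n\leq51\,g_{n-2}m^n.
\end{equation*}

Let $x$ be isotropic.
Its orbit is determined by the definite unimodular lattice $\Lambda=x^{\perp}/\Z x$ of rank $n-2$, which lies in one of at most two genera.
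Our conditions say that the Fourier--Jacobi coefficients of index $j<m$ vanish.
The $j$-th coefficient is an $\Or(\Lambda)$-invariant Jacobi form for the even part $\Lambda_0$ and a subgroup of index $\leq3$ in ${\rm SL}_2(\Z)$.
By the theta decomposition, it corresponds to a vector-valued modular form of weight $<nm$.
The rank of that form is the number of $\Or(\Lambda)$-orbits in $\Lambda_0^{\vee}/j\Lambda_0$,
which is at most $(4+o(1))j^{n-2}/|\Or(\Lambda)|$.
The space of such forms has dimension at most $nm/4+O(1)$ times the rank.
Summing over $j$ and $\Lambda$ and using \eqref{mass}, we get at most $\frac{4n}{n-1}g_{n-2}m^n\leq5g_{n-2}m^n$ conditions.

Altogether the cusps impose fewer than $120\,g_{n-2}m^n$ conditions.
The forms with divisor $\geq m(H_1+H_2)$ span a space of dimension
\begin{equation*}
\vol(n\LL-H_1-H_2)\cdot\LL^n\cdot m^n/n!+o(m^n).
\end{equation*}
By Theorem \ref{canonical}, $\F_L$ is of general type as soon as $\vol(n\LL-H_1-H_2)$ exceeds $120\,n!\,g_{n-2}/\LL^n$.
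The duplication formula gives
\begin{equation*}
g_{n+2}/g_{n-2}=4(2\pi)^{-2n}(n-2)!\,n!.
\end{equation*}
So for odd $L$ this threshold is at most $15(2\pi)^{2n}/(n-2)!$.
At $n=25$ the latter is less than $5\cdot10^{18}<6^{25}$, and it is multiplied by less than $2$ when $n$ increases by $1$.
For even $L$ the bound is $2^n$ times larger.
\end{proof}

\section{The case $n\geq23$}\label{sec:large}

\subsection{The case $n=23,24$}

Here $L$ is odd.
The cusp forms $\Psi_{D_3}$ and $\Psi_{D_2}$ have weight $k=18$ and $k=14$ respectively, and vanish on $H_1+H_2$ by \eqref{D-tower}.
The translations of $\Or^+(L)$ at each cusp belong to $\Ost(L_0)$, so these forms vanish to order $\geq1$ on the boundary.
Take the product of their translates under $\Or^+(L)/\Ost(L_0)$.
It shows that $K_X-(n-k)\LL$ is $\Q$-effective on the compactification $X$ of Theorem \ref{canonical}.
Since $k<n$, the variety $\F_L$ is of general type.

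\subsection{A lower bound for the volume}

Let $t>0$ and $a,b\geq0$.
Suppose that we have numbers $w,w',h'$ and $h\neq0$, with $t>ha$ and $t>h'a$, satisfying the following.
\begin{itemize}
\item[(i)] For every hyperplane $Y$ in $H_2$ and all $0\leq u\leq a$,
\begin{equation*}
\deg H_2\cdot\vol((t\LL-uH_2)|_Y)\leq w(t-hu)^{n-1}.
\end{equation*}
\item[(ii)] $\deg H_1\leq w'$, and $\deg(H_2|_{Y'})\geq h'$ for every hyperplane $Y'$ in $H_1$.
\end{itemize}

\begin{lemma}\label{loss}
We have $\vol(t\LL-aH_2-bH_1)\geq t^n(1-\ell_2-\ell_1)$, where
\begin{equation*}
\ell_2=\frac{w}{h}\Bigl(1-\Bigl(1-\frac{ha}{t}\Bigr)^n\Bigr), \qquad
\ell_1=w'\Bigl(1+\frac{b-h'a}{t}\Bigr)^n.
\end{equation*}
\end{lemma}

\begin{proof}
We apply Proposition \ref{volume} (2) twice, starting from $\vol(t\LL)=t^n$.
By (i), subtracting $aH_2$ lowers the volume by at most $t^n\ell_2$.
On a hyperplane $Y'$ of $H_1$ we have $\deg(H_1|_{Y'})\geq-1$, so $t\LL-aH_2-uH_1$ has degree $\leq t-h'a+u$ there.
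By Proposition \ref{volume} (1), subtracting $bH_1$ then lowers the volume by at most $t^n\ell_1$.
\end{proof}

By Proposition \ref{volume} (1), condition (i) holds whenever
\begin{equation}\label{simple}
w\geq\deg H_2, \qquad h\leq\deg(H_2|_Y) \quad\text{for all } Y \text{ in } H_2.
\end{equation}
The values $h=-1$ and $h'=0$ are always allowed.

For odd $L$ and $n\geq27$, Lemma \ref{restricted degree} gives better values.
If the vectors defining $Y$ and $Y'$ are not characteristic, then
\begin{equation}\label{hh}
\deg(H_2|_Y)+1\approx\frac{\gamma_{n-1}}{4\sqrt2}\Bigl(1+2\Bigl(\frac34\Bigr)^{(n-1)/2}\Bigr), \qquad
\deg(H_2|_{Y'})\approx\frac{\gamma_{n-1}}{4}.
\end{equation}
For characteristic vectors the degrees are larger.

Finally, let $L=I_{2,26+r}$ with $0\leq r\leq3$, and let $0\leq\theta\leq1$ be rational.
Lemma \ref{product} shows that
\begin{equation*}
\vol(n\LL-H_1-H_2)\geq\vol(t\LL-aH_2-bH_1)
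\end{equation*}
for
\begin{equation}\label{theta}
t=n-\theta(12+r(r+1)), \qquad a=1-\theta, \qquad b=1+2r\theta.
\end{equation}
With $\theta=0$ this holds trivially for every $n$.

\subsection{The case $n\geq25$, $n\neq29$}

Let $L$ be even.
If $n=26$, the form $\Phi_{12}$ gives $\vol(26\LL-H_2)=14^{26}$.
If $n\geq34$, then $\deg H_2\approx\gamma_n/2$ is less than $0.33$.
Lemma \ref{loss} with $t=n$, $a=1$, $h=-1$ gives $\ell_2<0.33(e-1)<0.6$, and $\ell_1=0$.
In both cases the volume exceeds $12^n$, and Proposition \ref{cusp} applies.

Let $L$ be odd.
If $n=25$, Lemma \ref{product} gives $\vol(25\LL-H_1-H_2)\geq13^{25}$.
If $n\geq32$, we take $\theta=0$, $w=0.45$, $h=-1$, $w'=10^{-5}$ and $h'=0$, and get $\ell_2+\ell_1<0.8$.
In the other cases we use \eqref{H1H2}, \eqref{simple}, \eqref{hh} and \eqref{theta} with the following values.
\begin{center}
\small
\begin{tabular}{c|cccc|cccc|cc}
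$n$ & $\theta$ & $t$ & $a$ & $b$ & $w$ & $h$ & $w'$ & $h'$ & $\ell_2\leq$ & $\ell_1\leq$\\ \hline
26 & 1 & 14 & 0 & 1 & 7 & $-1$ & $7.4\cdot10^{-4}$ & 0 & 0 & 0.005\\
27 & 1 & 13 & 0 & 3 & 5 & $-1$ & $3.6\cdot10^{-4}$ & 0 & 0 & 0.1\\
28 & $4/5$ & $68/5$ & $1/5$ & $21/5$ & 2.70 & 1.98 & $1.7\cdot10^{-4}$ & 4 & 0.77 & 0.09\\
30 & 0 & 30 & 1 & 1 & 1.129 & 0.28 & $3.5\cdot10^{-5}$ & 0 & 0.989 & 0.001\\
31 & 0 & 31 & 1 & 1 & 0.713 & $-0.19$ & $3.5\cdot10^{-5}$ & 0 & 0.79 & 0.001
\end{tabular}
\end{center}
In every case $\vol(n\LL-H_1-H_2)\geq13^n/100>6^n$, so $\F_L$ is of general type by Proposition \ref{cusp}.

\subsection{The case $n=29$}

Here the values given by \eqref{simple} narrowly fail.
We improve them by restricting to a subdomain of codimension $2$ in $Y$, on which $H_2$ has larger degree.

\begin{lemma}\label{flag}
For $L=I_{2,29}$, condition {\rm (i)} holds with $w=1.784$ and $h=1.094$.
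\end{lemma}

\begin{proof}
Let $Y=\delta^{\perp}$ for a root $\delta$.
Characteristic vectors of $L$ have norm $\equiv3$ mod $8$, so $\delta$ is not characteristic.
Let $\Sigma$ be the set of characteristic vectors of norm $11$ orthogonal to $\delta$.

Let $B_1$ be the divisor on $Y$ given by the sum of $c^{\perp}$ over the pairs $\pm c\in\Sigma$.
The halves of the characteristic vectors orthogonal to $\delta$ form two cosets of the even part of $\delta^{\perp}\cap L$, which has determinant $8$.
By \eqref{degree},
\begin{equation*}
\deg B_1\approx\frac{\gamma_{28}}{\sqrt8}\Bigl(\frac{11}{8}\Bigr)^{14}, \qquad\text{so}\quad \deg B_1<329.1.
\end{equation*}

Let $Y_1=\langle\delta,c\rangle^{\perp}$ be any hyperplane of $B_1$.
The lattice $\langle\delta,c\rangle$ has squarefree determinant $22$.
It is thus primitive, and its complement is even.
Let $B_2$ be the divisor on $Y_1$ given by the sum of $(c')^{\perp}$ over the $c'\in\Sigma$ with $(c,c')=-1$.
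The projections of the vectors $c'/2$ are the vectors of norm $30/11$ in a single coset. Hence
\begin{equation*}
\deg B_2\approx\frac{\gamma_{27}}{\sqrt{22}}\Bigl(\frac{15}{11}\Bigr)^{27/2}, \qquad\text{so}\quad \deg B_2<227.9.
\end{equation*}

Let $Y_2=\langle\delta,c,c'\rangle^{\perp}$ be any hyperplane of $B_2$.
The vectors $x=(c-c')/2$ and $x'=(c+c')/2$ lie in $L$.
They are orthogonal, of norm $5$ and $6$.
The only proper integral overlattice of $P=\langle\delta,x,x'\rangle$ is obtained by adding the root $(\delta+x')/2$.
That root has odd pairing with $c$, so it is not in $L$.
Thus $P$ is primitive, and its complement is even of determinant $60$.

We estimate three degrees on $Y_2$. By Lemma \ref{restricted degree},
\begin{equation*}
\deg(H_2|_{Y_2})+1\approx\frac{\gamma_{26}}{2\sqrt{60}}
\Bigl(1+4\bigl(\tfrac{49}{60}\bigr)^{13}+2\bigl(\tfrac34\bigr)^{13}+2\bigl(\tfrac23\bigr)^{13}
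+2\bigl(\tfrac35\bigr)^{13}+8\bigl(\tfrac{17}{30}\bigr)^{13}+\cdots\Bigr).
\end{equation*}
The terms shown in parentheses add up to more than $1.3528$, and the omitted ones are nonnegative.
Hence $\deg(H_2|_{Y_2})>1.094$.

Next we sort the pairs $\pm c''\in\Sigma$ by $p=(c'',x)$ and $q=(c'',x')$.
Here $q$ is even and $p$ is odd, and we choose the sign so that $p>0$.
Put
\begin{equation*}
m(p,q)=\frac18\Bigl(11-\frac{p^2}{5}-\frac{q^2}{6}\Bigr).
\end{equation*}
Each such $(p,q)$ with $m(p,q)>0$ contributes to $B_1|_{Y_2}$ one divisor $Z(m(p,q),\mu)$, of degree $\approx\gamma_{26}\,m(p,q)^{13}/\sqrt{60}$.
It contributes to $B_2|_{Y_2}$ exactly when $p+q=\pm1$.
The largest terms are as follows.
\begin{center}
\begin{tabular}{c|cccccc}
$(p,q)$ & $(1,0)$ & $(1,\pm2)$ & $(1,\pm4)$ & $(3,0)$ & $(3,\pm2)$ & $(3,\pm4)$\\ \hline
$m$ & $27/20$ & $19/15$ & $61/60$ & $23/20$ & $16/15$ & $49/60$\\
$m^{13}>$ & 49.469 & 21.607 & 1.239 & 6.152 & 2.314 & 0.071
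\end{tabular}
\end{center}
The sum of $m^{13}$ over these terms exceeds $106.08$.
The sum over $(1,0)$, $(1,-2)$, $(3,-2)$, $(3,-4)$ exceeds $73.46$.
We have $m=0$ only for $(p,q)=(5,\pm6)$, so $Y_2$ lies in two hyperplanes of $B_1$ and in one of $B_2$.
It follows that
\begin{equation*}
\deg(B_1|_{Y_2})>326.5, \qquad \deg(B_2|_{Y_2})>226.5.
\end{equation*}

Now we apply Proposition \ref{volume} (2) to $B_1$ on $Y$ and to $B_2$ on $Y_1$, each time with $s\to\infty$.
The volumes of the subtracted classes are eventually $0$, because their degrees become negative.
Applying Proposition \ref{volume} (1) on $Y_2$, we see that $\vol((t\LL-uH_2)|_Y)$ is at most
\begin{equation*}
28\cdot329.1\cdot27\cdot227.9\int_0^{\infty}\!\!\int_0^{\infty}(t-1.094u-326.5u_1-226.5u_2)_+^{26}\,du_2\,du_1.
\end{equation*}
This equals
\begin{equation*}
\frac{329.1\cdot227.9}{326.5\cdot226.5}\,(t-1.094u)^{28}\leq1.0142\,(t-1.094u)^{28}.
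\end{equation*}
By \eqref{H1H2} we have $\deg H_2<1.7585$, and $1.0142\cdot1.7585<1.784$.
\end{proof}

We take $\theta=4/7$ in \eqref{theta}, so that $(t,a,b)=(107/7,\,3/7,\,31/7)$.
By \eqref{H1H2} and \eqref{hh} we may take $w'=7.6\cdot10^{-5}$ and $h'=2.69$.
With Lemma \ref{flag} we obtain
\begin{equation*}
\ell_2<0.971, \qquad \ell_1<0.022.
\end{equation*}
Lemma \ref{loss} gives $\vol(29\LL-H_1-H_2)>15^{29}/200>6^{29}$.
So $\F_L$ is of general type by Proposition \ref{cusp}, and Theorem \ref{main} is proved.

\end{document}
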